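\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}{Hypothesis}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde O}
\newcommand{\one}{\mathbf 1}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\title{A Fixed Superlinear Barrier for Every Better-than-2 Approximation\\ of Undirected Weighted Diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
One run of Dijkstra's algorithm approximates the Diameter of a graph within a factor of $2$. For undirected graphs, the known results suggest that slightly more time buys a slightly better factor. Cairo, Grossi and Rizzi achieve a factor below $2$ in $O(m^{1+\delta})$ time for every $\delta>0$, up to an additive error proportional to the largest edge weight. The exponents of the known lower bounds also tend to $1$ as the factor tends to $2$. It has been conjectured that a true $(2-1/k)$-approximation is possible in $\tO(m^{1+1/k})$ time.

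We show that, conditionally, no trade-off of this kind exists for weighted undirected graphs. There is a constant $c>0$, \emph{independent of $\eps$}, such that no $(2-\eps)$-approximation runs in $O(m^{1+c})$ time, even when the weights are bounded by a constant. For combinatorial algorithms, this holds unless one can decide combinatorially, in truly subcubic time, whether a graph has diameter at most $2$. For all algorithms, it holds under a new hypothesis on a sparse version of Triangle Collection. The same bounds hold for Bichromatic Diameter.
\end{abstract}

\section{Introduction}
The Diameter of a graph is the largest distance between two of its vertices. Determining how well it can be approximated in a given amount of time is a central problem of fine-grained complexity. In a graph with $n$ vertices and $m$ edges, a single shortest paths computation gives a $2$-approximation in $\tO(m)$ time.\footnote{$\tO$ suppresses polylogarithmic factors.} A line of work \cite{ACIM,RV,CLRSTV} gives a $3/2$-approximation in $\tO(m^{3/2})$ time. The same time suffices for a $2$-approximation of $ST$-Diameter \cite{BRSVW} and, as Dalirrooyfard, Vassilevska Williams, Vyas and Wein \cite{DVVW} showed, for a $5/3$-approximation of Bichromatic Diameter. All three algorithms work in weighted undirected graphs. Each has a simpler ``almost'' version with an additive error, and in each case the error can be removed at no cost in sparse graphs.

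For smaller running times, Cairo, Grossi and Rizzi \cite{CGR} gave a scheme for undirected graphs, which was recently derandomized \cite{KRQV}. If the weights are at most $M$, it finds in $\tO(mn^{1/k})$ time a distance of at least
\[
\frac{2^{k-1}}{2^k-1}\,\mathrm{diam}(G)-\frac{2^{k-1}-1}{2^k-1}\,M .
\]
Its additive term has not been removed. The algorithms of Abboud, Dalirrooyfard, Li and Vassilevska Williams \cite{ADLV} have no additive term, but their exponents stay above $1.4$.

The work on lower bounds \cite{RV,BRSVW,Li,DW,Bonnet} culminated in a theorem of Dalirrooyfard, Li and Vassilevska Williams \cite{DLV}. It states that any factor below $2-1/k$ requires $m^{1+1/(k-1)-o(1)}$ time in undirected graphs, unless $k$-Orthogonal Vectors ($k$-OV) has a polynomially faster algorithm than brute force. A matching algorithm would give a $(2-1/k)$-approximation in $\tO(m^{1+1/k})$ time. Li \cite{Li} essentially achieved this with nondeterministic and co-nondeterministic algorithms, and it has been conjectured to be the true trade-off (see \cite[Conjecture~2]{Bonnet} and the discussion in \cite{KRQV}). We study a much weaker form of this conjecture:

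\begin{center}
\emph{Is it true that for every $\delta>0$, some factor below $2$ can be achieved\\ in $O(m^{1+\delta})$ time in weighted undirected graphs?}
\end{center}

\subsection{Our Results}
We give a conditional negative answer. Table~\ref{tab} compares it with the earlier bounds.

\begin{table}[h]
\centering
\begin{tabular}{|c||c|c|c|}
\hline
 & Runtime & Approx. & Comments\\ \hline\hline
Upper bounds & $\tO(m)$ & $2$ & folklore\\
 & $\tO(mn^{1/k})$ & almost $2-1/2^{k-1}$ & additive error \cite{CGR,KRQV}\\
 & $\tO(m^{3/2})$ & $3/2$ & \cite{CLRSTV}\\ \hline\hline
Lower bounds & $m^{1+1/(k-1)-o(1)}$ & below $2-1/k$ & from $k$-OV \cite{DLV}\\
 & $m^{1+c}$, $c$ fixed & \textbf{anything below $2$} & Corollary~\ref{cor:main}\\ \hline
\end{tabular}
\caption{Diameter in weighted undirected graphs.}\label{tab}
\end{table}

\paragraph*{The source problems.}
Because of Li's algorithms, such a reduction must start from a problem in which both answers can be certified quickly. We use two problems of this kind.

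The first is \emph{Diameter-2}: decide whether an unweighted $n$-vertex graph has diameter at most $2$. Fast matrix multiplication solves it in truly subcubic time. Whether a \emph{combinatorial} algorithm can do so is an old question (see \cite{ACIM,RV}); we use this word in its usual informal sense. Combinatorial Boolean matrix multiplication saves only a subpolynomial factor \cite{CLW}.

\begin{hypothesis}\label{h1}
For no $\eta>0$ does a combinatorial algorithm solve Diameter-2 in $O(n^{3-\eta})$ time.
\end{hypothesis}

The second is a sparse version of the Triangle Collection problem of Abboud, Vassilevska Williams and Yu \cite{AVY}. Fix $\gamma\in(0,1)$ and let $\sigma=\lceil n^\gamma\rceil$. An instance of \emph{Sparse Triangle Collection} is a graph with $\sigma$ special vertices $1,\dots,\sigma$ and classes $P_1,\dots,P_\sigma,Q_1,\dots,Q_\sigma$ of $n$ vertices each. The edges between any $P_j$ and any $Q_{j'}$ form a graph of maximum degree at most $\sigma$. The question is whether, for all $(j_1,j_2,j_3)$, the special vertex $j_1$ forms a triangle with a vertex of $P_{j_2}$ and a vertex of $Q_{j_3}$. Checking every edge against every special vertex takes $O(n\sigma^4)$ time.

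\begin{hypothesis}\label{h2}
There is a $\gamma\in(0,1)$ such that for no $\eta>0$ can Sparse Triangle Collection be solved in $O(n\sigma^{4-\eta})$ time.
\end{hypothesis}

Both hypotheses refer to randomized algorithms on a word RAM. Hypothesis~\ref{h1} is not known to follow from the combinatorial hardness of Boolean matrix multiplication. Hypothesis~\ref{h2} is new. It has the same ``for all, there exists'' form as the All-Nodes $k$-Cycle hypothesis of \cite{ADLV}. For small $\gamma$ its graphs are too sparse for the matrix multiplication methods that we know of, including the lopsided triangle algorithm of \cite{AV}. Several prominent hypotheses have recently been refuted \cite{AV,Fischer}, so we state our main result as an unconditional reduction.

\begin{theorem}\label{thm:main}
There are absolute constants $D\in\mathbb N$ and $c_0>0$ with the following property. Suppose that an $O(m^{1+\delta})$ time algorithm distinguishes diameter at most $D$ from diameter at least $2D$ in connected undirected graphs with weights in $\{1,\dots,2D\}$.
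\begin{enumerate}
\item If $\delta\le c_0$, then Diameter-2 can be solved in $\tO(n^{3-3c_0})$ time. The reduction is combinatorial.
\item If $\delta\le c_0\gamma$, then Sparse Triangle Collection can be solved in $\tO(n\sigma^{4-3c_0})$ time.
\end{enumerate}
The resulting algorithms are randomized and correct with high probability.
\end{theorem}

\begin{corollary}\label{cor:main}
Under Hypothesis~\ref{h2} there is a $c>0$ such that, for every $\eps>0$, no $O(m^{1+c})$ time algorithm gives a $(2-\eps)$-approximation of Diameter in undirected graphs with bounded nonnegative integer weights. Under Hypothesis~\ref{h1} the same holds for combinatorial algorithms. Both statements also hold for Bichromatic Diameter.
\end{corollary}

Thus the exponent of the problem jumps at factor $2$, and the additive term of Cairo, Grossi and Rizzi cannot be removed for large $k$, even at the price of a worse factor below $2$. The conjectured trade-off fails for weighted graphs for all large $k$.

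Our constant $c_0$ is extremely small, and we make no attempt to optimize it. The construction uses edges whose weight is comparable to the diameter. It does not settle the trade-off for unweighted graphs.

\paragraph*{Technique.}
Both source problems ask whether every query in a long list has a witness. We take a batch of queries, called \emph{tests}, and give each test a coordinate. The skeleton of our graph is a small set of vectors, with an edge between every two of them whose length is their $\ell_\infty$ distance. For each test $a$ there are vectors $s_a$ and $t_a$ whose $a$-coordinates are $D$ and $-D$. A witness for $a$ opens a shortcut on which the $a$-coordinate changes faster than the distance travelled. Without a witness there is no such shortcut, and so $d(s_a,t_a)\ge 2D$.

There are two difficulties. First, the graph must be polynomially smaller than the cost of brute force, so every edge of a shortcut has to be shared by many tests. At the same time, the witnesses of other tests must not help $a$. We achieve this with \emph{lanes}, in which the tests follow overlapping paths of a high-girth graph and check their witnesses again and again.

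Second, when all tests have witnesses, \emph{all} distances must be at most $D$, with no loss. Sharing forces a lane to contain vectors with many large coordinates. These create new far pairs, which need new lanes, which create more far pairs. We show that the process can be closed off. Lanes on \emph{rows} and \emph{columns} connect the vectors $s_a$ and $t_b$. The pairs they create are repaired by lanes on much larger sets of tests, the \emph{fibers}. The vectors of fiber lanes are small enough to be handled by the row and column lanes again. A third gadget, the \emph{bridge}, recovers the distance that is lost when a path ends in the interior of a gadget.

\paragraph*{Related ideas.}
Abboud et al.\ \cite{ADLV} used a ``for all, there exists'' problem and $\ell_\infty$ geometry to prove hardness for Roundtrip Diameter, and suggested that new source problems might help in the undirected case. Dahlgaard \cite{Dahlgaard} reduced Triangle Collection to distinguishing diameter $3$ from $4$. Systems of paths that share edges but not long subpaths appear in lower bounds for shortcuts and spanners \cite{Hesse,AB}. Removing short cycles to obtain large gaps is the theme of \cite{ABKZ}. Our groups come from the partially commutative Magnus embedding \cite{DK}.

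\section{Preliminaries}
We write $d(u,v)$ for graph distance, $\|x\|$ for the $\ell_\infty$ norm, and $\one_S$ for the indicator vector of $S$. All cosets are left cosets. We fix $L=2000$. Until Section~\ref{sec:lb} we allow rational edge lengths and aim for diameter $1000$ versus $2000$.

\subsection{Preliminaries for the source problems}
We treat the two problems together. In each there is a \emph{query} for every element of $\Z_\sigma^k$, and we must decide whether all queries are true. Brute force takes $O(W)$ time per query.
\begin{itemize}
\item For Diameter-2, let $k=2$ and $\sigma=W=n$. Let $A_j$ be the closed neighborhood of vertex $j$. The query $(j_1,j_2)$ is true if $A_{j_1}\cap A_{j_2}\ne\emptyset$. Put $f(i)=2$ for odd $i$ and $f(i)=1$ for even $i$.
\item For Sparse Triangle Collection, let $k=3$ and $W=n\sigma$. The query $(j_1,j_2,j_3)$ is true if the required triangle exists. Put $f(i)=3$ for $i\equiv1\pmod 4$, $f(i)=2$ for $i\equiv3\pmod 4$, and $f(i)=1$ for even $i$. In $\tO(n\sigma^3)$ total time we split the edges between each $P_j$ and $Q_{j'}$ into $\sigma$ matchings \cite{COS}.
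\end{itemize}
The $i$th step of a lane will perform a check that does not depend on coordinate $f(i)$ of the query.

\subsection{Preliminaries for the construction}
Let $q$ be a prime. Consider words in the letters $X_{\alpha,i}$, where $1\le\alpha\le10$ and $0\le i\le L+1$. We identify words that differ by swapping adjacent letters $X_{\alpha,i}$ and $X_{\alpha,i+1}$. A \emph{run} is a maximal contiguous subword with a single value of $\alpha$. A word is \emph{dead} if it has more than $5$ runs, or a run longer than $2\cdot10^7$, or if swaps can make two equal letters adjacent. Otherwise it is \emph{live}.

Every word containing a dead word is dead. Setting the dead words to zero therefore gives an $\mathbb F_q$-algebra whose basis is the set of live words. Its dimension is an absolute constant. In this algebra,
\[
H_{\alpha,i}=\{1+xX_{\alpha,i}: x\in\mathbb F_q\}
\]
is a multiplicative group of order $q$ that commutes with $H_{\alpha,i+1}$. Let $F_\alpha$ be the group generated by $H_{\alpha,0},\dots,H_{\alpha,L+1}$, and let $\Gamma$ be the group generated by $F_1,\dots,F_{10}$. Choose a prime $q'\in[q|\Gamma|,2q|\Gamma|]$, and let $V$ be the group $F_1$ constructed over $\mathbb F_{q'}$. The set of \emph{tests} is
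\[
\Omega=\Gamma\times V\times V,\qquad\text{so that } |\Omega|=q^{O(1)} .
\]
The cosets of $\Gamma$ in $\Omega$ are \emph{blocks}. The cosets of $F_1,\dots,F_5$ are \emph{rows}, the cosets of $F_6,\dots,F_{10}$ are \emph{columns}, and the cosets of the two factors $V$ are \emph{fibers}. Thus each test lies on five rows and five columns, all inside its block, and on two fibers, which meet its block only in that test. We also speak of rows and columns of $\Gamma$ itself.

A \emph{line} is a row, a column or a fiber. Each line $\ell$ is a coset of a group $F$ with generating subgroups $H_0,\dots,H_{L+1}$. Their common order, $q$ or $q'$, is denoted by $r_\ell$. The \emph{track graph} $\Lambda_\ell$ has layers $0,\dots,L$, and the vertices of layer $i$ are the cosets $aH_iH_{i+1}$ with $a\in\ell$. For $1\le i\le L$, each coset $aH_i$ is an edge, joining $aH_{i-1}H_i$ to $aH_iH_{i+1}$. So $\Lambda_\ell$ has $O(|\ell|/r_\ell^2)$ vertices and $O(|\ell|/r_\ell)$ edges. The vertices and edges containing a test $a$ form a path, the \emph{track} of $a$.

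\begin{lemma}\label{lem:girth}
The girth of $\Lambda_\ell$ is greater than $10^7$.
\end{lemma}
\begin{proof}
Let $\hat F$ be the group generated by $H_0,\dots,H_{L+1}$, subject only to consecutive subgroups commuting. It is the amalgam of the groups $H_i\times H_{i+1}$ along a path. Hence its coset graph, defined like $\Lambda_\ell$, is a tree \cite[Ch.~I, \S4.4, Theorem~9]{Serre}.

Consider a nonidentity element of $\hat F$ that is a product of at most $2\cdot10^7$ elements of $\bigcup_iH_i$, and take a shortest such product. The word formed by its letters is live, since otherwise two factors could be merged. In the image of the element in $F$, this word has a nonzero coefficient. So the image is not $1$.

Now suppose that $\Lambda_\ell$ has a cycle with $p\le10^7$ edges. Pick a test $a_j$ in its $j$th edge, and put $a_{p+1}=a_1$. Each $a_j^{-1}a_{j+1}$ lies in the group $H_iH_{i+1}$ of the vertex between the two edges, and the product of these elements is $1$. By the previous paragraph, their lifts to $\hat F$ also multiply to $1$. The partial products define a closed walk in the tree. It does not backtrack, because it maps onto a translate of the cycle. This is a contradiction.
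\end{proof}

For a row $\rho$, let $N(\rho)$ be the set of tests outside $\rho$ that lie on a column meeting $\rho$. For a column $\kappa$, define $N(\kappa)$ in the same way using rows.

\begin{lemma}\label{lem:lines}
Let $N$ be a column, or a set $N(\rho')$ for a row $\rho'$. The following hold, as do the statements with rows and columns exchanged.
\begin{enumerate}
\item Every row meets $N$ in at most one test.
\item For every test $a$, at most one row through $a$ meets $N\setminus\{a\}$.
\item If a row $\rho$ and a column $\kappa$ meet in $a$, then $N(\rho)\cap N(\kappa)=\emptyset$. In particular, no row through $a$ meets $N(\rho)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the bipartite incidence graph between the tests and the rows and columns. A cycle through $p\le5$ lines gives $g_1\cdots g_p=1$, where $g_j\in F_{\alpha_j}\setminus\{1\}$ and $\alpha_j\neq\alpha_{j+1}$. But the part of this product spanned by words with $p$ runs is $(g_1-1)\cdots(g_p-1)$, which is nonzero. So the incidence graph has girth at least $12$.

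A failure of (1) or (2) gives two different non-backtracking walks of length at most $5$ with the same endpoints. They start at the line defining $N$, and end at the offending row or at $a$, respectively. A test in $N(\rho)\cap N(\kappa)$ is reached from $\rho$ by two such walks, one arriving through a column and one through a row. In each case there would be a cycle of length at most $10$.
\end{proof}

Call a map $\lambda:\Omega\to\Z_\sigma^k$ a \emph{labeling} if, on every coset of every generating subgroup with index $i$, only coordinate $f(i)$ of $\lambda$ varies.

\begin{lemma}\label{lem:label}
If $|\Omega|\le\sigma$, an injective labeling can be computed in $q^{O(1)}$ time.
\end{lemma}
\begin{proof}
For $1\le j\le k$, let $K_j\le\Omega$ be generated by all generating subgroups whose index $i$ has $f(i)\ne j$. Give the cosets of $K_j$ distinct numbers in $\Z_\sigma$, and let $\lambda(a)_j$ be the number of $aK_j$. This is a labeling. In each of the three factors of $\Omega$, the elements of $K_j$ involve no letter with $f(i)=j$. Hence $\bigcap_jK_j=\{1\}$, and $\lambda$ is injective.
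\end{proof}

Throughout Sections~\ref{sec:gadgets} and~\ref{sec:graph} we fix a labeling $\lambda$. A test $a$ is \emph{true} or \emph{false} according to the query $\lambda(a)$.

\subsection{Organization}
Section~\ref{sec:gadgets} builds lanes and bridges. Section~\ref{sec:graph} assembles them into a graph whose diameter reveals whether all tests are true. Section~\ref{sec:lb} deduces the lower bounds.

\section{Gadgets}\label{sec:gadgets}
A \emph{gadget on a set $\ell\subseteq\Omega$} is a weighted undirected graph with two kinds of vertices. Its \emph{ports} are vectors in $\R^\Omega$. Its other vertices are \emph{inner}, and each inner vertex $v$ is assigned a \emph{center} $c_v\in\R^\Omega$. Every $a\in\ell$ has an entry port $p_a$ and an exit port $o_a$, which it may share with other tests.

The gadget is \emph{sound} if for every false test $a\in\Omega$ there is a real function $\Phi$ on its vertices such that
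\begin{itemize}
\item along every edge, $\Phi$ changes by at most the length of the edge;
\item $\Phi(x)=x(a)$ for every port $x$;
\item for every inner vertex $v$, we have $|\Phi(v)-c_v(a)|\le1$ if $a\in\ell$, and $\Phi(v)=c_v(a)$ if $a\notin\ell$.
\end{itemize}
Negating all ports and centers preserves soundness. In the gadgets below, the ports and centers do not depend on the input or on $\lambda$.

\subsection{Lanes}
A lane has length $3$, but it lowers the coordinate of a true test by $3+g$. Meanwhile, the coordinates outside its line follow a prescribed \emph{background} $\beta$.

\begin{lemma}\label{lem:lane}
Let $\ell$ be a line, $h\in\R$ and $0\le g\le1000$. Let $\beta:[0,3]\to\R^{\Omega\setminus\ell}$ be $1$-Lipschitz. There is a sound gadget on $\ell$, the \emph{lane} $(\ell,h,g,\beta)$, in which every inner vertex $v$ has a time $\theta_v\in[1,2]$ and the following hold.
\begin{enumerate}
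\item Outside $\ell$, we have $p_a=\beta(0)$, $c_v=\beta(\theta_v)$ and $o_a=\beta(3)$.
\item On $\ell$, we have $p_a\le h$, $c_v\le h-1-\theta_v$ and $o_a\le h-3$, and all three are at least $h-3-g$.
\item $p_a(a)=h$ and $o_a(a)=h-3-g$. If $a$ is true, then $d(p_a,o_a)\le3$.
\item There are $O(W|\ell|/r_\ell)$ edges, $O(W|\ell|/r_\ell^2)$ inner vertices, and $O(|\ell|)$ distinct ports and centers.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Construction of the inner graph.}
We place $W$ inner vertices above each vertex of $\Lambda=\Lambda_\ell$. Above each edge of $\Lambda$ we place a partial matching, with edges of length $1/L$. Call the result $I$. Everything in layer $i$ has time $\theta=1+i/L$. Below, $(j_1,\dots,j_k)$ is the label of any test in the coset under discussion. By the definition of a labeling, the coordinates that we use do not depend on this choice.

For Diameter-2, the vertices above each vertex of $\Lambda$ are copies of the $n$ input vertices. Above an edge $aH_i$ we join the two copies of each $e\in A_{j_1}$ if $i$ is odd, and of each $e\in A_{j_2}$ if $i$ is even.

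For Sparse Triangle Collection, a vertex in layer $i$ carries a copy of $P_{j_2}\times[\sigma]$ if $i\equiv0,1\pmod4$, and a copy of $Q_{j_3}\times[\sigma]$ otherwise. Above an edge $aH_i$ with $i$ odd, we join the two copies of $(e,\mu)$ whenever $e$ is adjacent to the special vertex $j_1$. For even $i$, we join $(e,\mu)$ to $(e',\mu)$ whenever $ee'$ is in the $\mu$th matching between $P_{j_2}$ and $Q_{j_3}$.

In both cases, a witness for $a$ gives a path of length $1$ in $I$ above the whole track of $a$. Conversely, any four consecutive edges of a track include three whose indices are odd, even and odd, and a path above these three exhibits a witness. Hence:
\begin{equation}\label{eq:block}
\text{if $a$ is false, no path of $I$ lies above four consecutive edges of the track of $a$.}
\end{equation}

\textbf{Construction of the ports and centers.}
For $0\le i\le L$ let
\[
\psi_i=h-1-\frac iL-g\cdot\frac{\max\{0,i-3\}}{L-3}.
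\]
Let $a\in\ell$ have track $z_0,\dots,z_L$. Let $d_a$ be the distance in $\Lambda$ after the edges of this track are deleted, with every remaining edge of length $1/L$. Define
\[
U_a(z)=\min\Big\{h-\theta_z,\ \min_i\big(\psi_i+d_a(z,z_i)\big)\Big\}.
\]
Then $h-2-g\le U_a(z)\le h-\theta_z$, so the values of $U_a$ span at most $1001$. Along an edge outside the track, $U_a$ changes by at most $1/L$. By Lemma~\ref{lem:girth}, distinct track vertices have $d_a$-distance greater than $1001$, so $U_a(z_i)=\psi_i$.

Outside $\ell$, define all vectors as in (1). For an inner vertex $v$ above $z$ and $b\in\ell$, let $c_v(b)=U_b(z)-1$. Each vertex $z$ in layer $0$ or $L$ gets a port, joined by edges of length $1$ to all inner vertices above $z$. On $\ell$ this port agrees with their center, with one exception: if $z$ is in layer $0$, we set its coordinate $b$ to $h$ for every test $b\in z$. The ports $p_a$ and $o_a$ are those of $z_0$ and $z_L$. Properties (1)--(4) follow directly.

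\textbf{Soundness.}
Let $a$ be false. If $a\notin\ell$, take $\Phi(v)=c_v(a)$ and use the fact that $\beta$ is $1$-Lipschitz. If $a\in\ell$, regard $U_a$ as a function on $I$ and put
\[
\Phi(v)=\min_{w\in I}\big(U_a(w)+d_I(v,w)\big).
\]
This function is $1$-Lipschitz on $I$ and is at most $U_a(v)$. We claim that
\begin{equation}\label{eq:lip}
U_a(v)-U_a(w)\le d_I(v,w)+2,
\end{equation}
and that the term $2$ can be dropped if $v$ lies above $z_0$.

This is clear if $d_I(v,w)\ge1001$. Otherwise, project a shortest path from $v$ to $w$ to $\Lambda$. The projection does not backtrack, because only a matching lies above each edge. It has fewer than $1001L$ edges. By Lemma~\ref{lem:girth}, it is therefore a path that meets the track of $a$ in at most one contiguous segment. By \eqref{eq:block}, this segment has at most three edges. Along each of them, the change in $U_a$ exceeds the length by at most $g/(L-3)$. Since $3g/(L-3)\le2$, we get \eqref{eq:lip}. If $v$ lies above $z_0$, the segment lies within $z_0,\dots,z_3$, where there is no excess.

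Hence $U_a(v)-2\le\Phi(v)\le U_a(v)$, that is, $|\Phi(v)-c_v(a)|\le1$. This also takes care of all edges to ports other than $p_a$. The neighbors of $p_a$ lie above $z_0$, so they have $\Phi(v)=h-1$, while $p_a(a)=h$.
\end{proof}

\subsection{Bridges}
A bridge gives only a small gain. Its advantage is that its exit port is essentially as high as its center, and that only $q$ colors are needed to separate the tests that use different exits.

For Diameter-2, a \emph{cell} is a coset of $H_{1,1}H_{1,2}$, and we give its $q$ cosets of $H_{1,2}$ distinct colors from $[q]$. For Sparse Triangle Collection, a cell is a coset of $H_{1,2}$, and we give its $q$ tests distinct colors. We color all blocks in the same way. This defines $\chi^+:\Omega\to[q]$, which is constant on fibers. Each cell lies in a row. Using $F_6$ in place of $F_1$ gives cells inside columns and a coloring $\chi^-$.

\begin{lemma}\label{lem:bridge}
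Every cell $C$ has a sound gadget, its \emph{bridge}, with the following properties.
\begin{enumerate}
\item All centers equal $640\cdot\one_C$, and all ports vanish outside $C$.
\item On $C$ we have $640\le p_a\le 641.5=p_a(a)$ and $638.5\le o_a\le640$. Moreover, $o_a(b)\le639$ for every $b\in C$ with the same color as $a$.
\item If $a$ is true, then $d(p_a,o_a)\le1.5$.
\item There are $O(W|C|/q)$ edges and $O(W|C|/q^2)$ inner vertices, provided that $q\le\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
We specify coordinates on $C$, and values of $\Phi$ for a false test $a\in C$, as offsets from $640$. For $a\notin C$ we take $\Phi$ identically zero.

\emph{Diameter-2.} The inner vertices are the $n$ input vertices. Each coset of $H_{1,1}$ in $C$ has an entry port, with offset $3/2$ on that coset and $0$ on the rest of $C$. It is adjacent to $A_{j_1}$. Each coset of $H_{1,2}$ has an exit port, with offset $-3/2$ on that coset and $0$ on the rest of $C$. It is adjacent to $A_{j_2}$. All edges have length $3/4$. If $a$ is false, its sets $A_{j_1}$ and $A_{j_2}$ are disjoint. Give $\Phi$ offset $3/4$ on the first, $-3/4$ on the second, and $0$ on all other inner vertices.

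\emph{Sparse Triangle Collection.} Here $j_2$ and $j_3$ are constant on $C$. The inner graph is the input graph between $P_{j_2}$ and $Q_{j_3}$. The port $p_a$ has offset $3/2$ at $a$ and $1/2$ on the rest of $C$, and is adjacent to the neighbors of $j_1=\lambda(a)_1$ in $P_{j_2}$. The port $o_a$ has offset $-1$ at $a$ and $0$ on the rest of $C$, and is adjacent to the neighbors of $j_1$ in $Q_{j_3}$. All edges have length $1/2$. Suppose that $a$ is false. In $P_{j_2}$, give $\Phi$ offset $1$ on the neighbors of $j_1$ and $0$ elsewhere. In $Q_{j_3}$, give it offset $-1/2$ on the neighbors of $j_1$ and $1/2$ elsewhere. An edge along which $\Phi$ changed by more than $1/2$ would complete a triangle with $j_1$.

In both cases, properties (1)--(4) can be read off from the construction.
\end{proof}

\section{The Diameter Instance}\label{sec:graph}
\begin{theorem}\label{thm:graph}
Given a labeling and $q\le\sigma$, we can construct in $\tO(W|\Omega|/q)+q^{O(1)}$ time a connected undirected graph with $O(W|\Omega|/q)+q^{O(1)}$ edges that has the following properties.
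\begin{enumerate}
\item All edge lengths lie in $(0,2000]$ and are multiples of $1/Z$, for an absolute constant $Z\in\mathbb N$.
\item If some test is false, the diameter is at least $2000$.
\item If all tests are true, the diameter is at most $1000$.
\end{enumerate}
\end{theorem}

\subsection{Construction of the graph}
The vertices are \emph{points}, which are vectors in $[-1000,1000]^\Omega$, and inner vertices of gadgets. All ports are points, and equal vectors are the same point. Any two points $x,y$ are joined by an edge of length $\|x-y\|$. To \emph{attach} an inner vertex to a vector means to add that vector as a point and join the two by an edge of length $1$. We always obey the following rule:
\begin{equation}\label{eq:rule}
\begin{gathered}
\text{an inner vertex $v$ of a gadget on $\ell$ is attached only to vectors $y$}\\
\text{with $y=c_v$ on $\ell$ and $\|y-c_v\|\le1$.}
\end{gathered}
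\end{equation}
The \emph{mirror image} of a construction or an argument is obtained by negating all vectors and exchanging rows with columns.

\paragraph*{Terminals.}
For each test $a$, the point $s_a$ equals $1000$ at $a$, $300$ at the other tests on the five rows through $a$, and $0$ elsewhere. The point $t_a$ is its mirror image.

\paragraph*{Block gadgets.}
On each row $\rho$ we build two lanes with $h=640$ and $g=500$.
\begin{itemize}
\item The \emph{bare} lane has background $0$.
\item The \emph{covered} lane has background $\beta(\theta)$ equal to $-(360+\theta)$ on $N(\rho)$, to $100$ on the other tests of the block outside $\rho$, and to $0$ outside the block.
\end{itemize}
In both lanes, $p_a(a)=640$ and $o_a(a)=137$. On $\rho$, the coordinates of $p_a$ lie in $[137,640]$ and those of $o_a$ lie in $[137,637]$. We also build a bridge on each cell inside a row, and the mirror images of all these gadgets.

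Let $v$ be an inner vertex of one of these gadgets, in a block $B$. If $v$ is in a covered lane, its \emph{reduced center} $\bar c_v$ is obtained from $c_v$ by moving the coordinates in $N(\rho)$ (or $N(\kappa)$, for the mirror image) one unit toward zero. Otherwise $\bar c_v=c_v$.

For $\mu\in[q]$ and $\nu\in\{1,2\}$, let $S^\pm_{\mu,\nu}$ be the set of tests $b$ with $\chi^\pm(b)=\mu$ whose $\nu$th $V$-component differs from that of $B$. We attach $v$ to $\bar c_v$ and to the $4q$ \emph{shifts}
\[
\bar c_v-\one_{S^+_{\mu,\nu}}\qquad\text{and}\qquad \bar c_v+\one_{S^-_{\mu,\nu}} .
\]

The ports and reduced centers of the gadgets in $B$ are the \emph{block points} of $B$. They vanish outside $B$, there are $O(|\Gamma|)$ of them, and those of different blocks are translates of each other. Define the \emph{width} of a block point as its largest coordinate minus its smallest. Lemmas~\ref{lem:lane} and~\ref{lem:bridge} give the following facts.
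\begin{itemize}
\item[(B1)] Block points have norm at most $641.5$. Reduced centers have norm at most $640$.
\item[(B2)] The coordinates of a block point that exceed $100$ either all lie in one row, or all lie in one set $N(\kappa)$ and are at most $363$. The mirror image holds for coordinates below $-100$.
\item[(B3)] Block points have width at most $1000$. Reduced centers have width at most $998$.
\end{itemize}
For (B3), the largest widths occur in covered lanes. They are at most $640+360$ for entry ports, $637+363$ for exit ports, and $(639-\theta_v)+(359+\theta_v)$ for reduced centers.

\paragraph*{Fiber lanes.}
A \emph{request} in a block $B$ is a tuple $(x,y,a,T)$ with $T\in\{998,999,1000\}$. Here $x$ and $y$ are block points or terminals of $B$, not both terminals, and
\[
x(a)-y(a)>T,\qquad |x(b)-y(b)|\le T\ \text{ for all } b\ne a .
\]
By (B1), if $x$ is a terminal then $x=s_a$, and if $y$ is a terminal then $y=t_a$.

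For each request, we build a lane on each of the two fibers $\ell$ through $a$. Suppose first that $y$ is not a terminal. Let $\tau=660$ if $x=s_a$, and $\tau=500$ otherwise. Let $R=T-\tau-3$, so that $R\ge335$. The lane is meant to be entered at distance $\tau$ from $x$ and left at distance $R$ from $y$. Its parameters are
\[
h=x(a)-\tau,\qquad g=x(a)-y(a)-T,\qquad\text{so that}\quad h-3-g=y(a)+R .
\]
For $b\in B\setminus\{a\}$, let $\beta(\theta)(b)$ be the number closest to $0$ that is within $\tau+\theta$ of $x(b)$ and within $T-\tau-\theta$ of $y(b)$. Such numbers exist because $|x(b)-y(b)|\le T$. The closest one is the median of $0$ and the two endpoints of the allowed interval, so it is $1$-Lipschitz in $\theta$. Copy this background to every block that $\ell$ meets, and use $0$ in the remaining blocks.

If $y=t_a$, we apply the same recipe to $(-y,-x,a,T)$ with $\tau=660$ and negate the result. Requests that are translates of each other along $\ell$ give the same lane, and we build it only once.

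We attach each inner vertex $v$ of a fiber lane on $\ell$ to
\[
c_v+\one_{(\rho\times V\times V)\setminus\ell}\qquad\text{and}\qquad c_v-\one_{(\kappa\times V\times V)\setminus\ell}
\]
for every row $\rho$ and every column $\kappa$ of $\Gamma$. These points and the ports of fiber lanes are the \emph{fiber points}.

When $y$ is not a terminal, we have $|\beta(\theta)(b)|\le\max\{0,|x(b)|-\tau,|y(b)|-R\}$, and the coordinates on $\ell$ lie between $y(a)+R\ge-306.5$ and $h\le340$. Together with the mirror image, this gives the following.
\begin{itemize}
\item[(F1)] Backgrounds of fiber lanes have norm at most $306.5$. Fiber points have norm at most $341$.
\item[(F2)] For $b\in B\setminus\{a\}$, the background is negative at $b$ only if $x(b)<-335$ or $y(b)<-335$. It is positive at $b$ only if $x(b)>335$ or $y(b)>335$.
\end{itemize}

\subsection{Size and edge lengths}
The block gadgets have $O(W|\Omega|/q)$ edges and $O(W|\Omega|/q^2)$ inner vertices in total. Each of these vertices has $4q+1$ attachments.

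Up to translation there are $O(|\Gamma|^2)$ requests, since $x$, $y$ and $T$ determine $a$. Each gives $2|V|$ lanes. One such lane has $O(W|V|/q')$ edges and $O(|\Gamma|\cdot W|V|/q'^2)=O(W|V|/q')$ attachments. Since $q'\ge q|\Gamma|$, the fiber lanes contribute
\[
O\big(|\Gamma|^2|V|^2W/q'\big)=O(W|\Omega|/q)
\]
edges. There are $q^{O(1)}$ points. They and their distances can be computed in $q^{O(1)}$ time without reading the input, and the remaining edges can then be listed directly.

The graph is connected, because every inner vertex is attached to a point. Coordinates of block points are multiples of $1/(L(L-3))$, and a fiber lane divides them by $L-3$ at most once more. So property (1) holds with $Z=L(L-3)^2$.

\subsection{Correctness when some test is false}
Let $a$ be false. Put $\Phi(x)=x(a)$ on points, and extend $\Phi$ to each gadget by soundness. Along a gadget edge or an edge between points, $\Phi$ changes by at most the length of the edge. Rule \eqref{eq:rule} gives the same for attachments. Therefore $d(s_a,t_a)\ge\Phi(s_a)-\Phi(t_a)=2000$.

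\subsection{Correctness when all tests are true}
Assume from now on that all tests are true. We first show that fiber lanes serve their requests, and that far pairs of block points are requests.

\begin{lemma}\label{lem:serve}
Let $(x,y,a,T)$ be a request in $B$ in which $y$ is not a terminal. Let $x',y'$ be points that agree with $x,y$ on $B$ and have absolute value at most $1$ outside $B$. If $x=s_a$, assume also that $y'\ge1000-T$ on $\ell\setminus\{a\}$ for some fiber $\ell$ through $a$. Then $d(x',y')\le T$.
\end{lemma}
\begin{proof}
Use the lane of the request on $\ell$, or on either fiber if $x\ne s_a$. It suffices to show that $\|x'-p_a\|\le\tau$ and $\|o_a-y'\|\le R$. On $B$, both bounds hold by construction. Outside $B$, both differences are at most $342$ by (F1). This proves the first bound. It also proves the second when $\tau=500$, since then $R\ge495$.

Now let $x=s_a$, so that $h=340$ and $R=T-663$. Outside $B\cup\ell$ we have $|o_a-y'|\le307.5\le R$. On $\ell\setminus\{a\}$ we have $y'-o_a\le307.5$ and $o_a-y'\le337-(1000-T)=R$.
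\end{proof}

\begin{lemma}\label{lem:unique}
Let $T\ge998$, and let $x,y$ be block points whose widths sum to at most $2T$. Then at most one test $a$ has $|x(a)-y(a)|>T$.
\end{lemma}
\begin{proof}
Suppose that two tests $a\neq b$ do. If $x(a)-y(a)>T$ and $y(b)-x(b)>T$, then adding the inequalities contradicts the bound on the widths. So we may assume that $x-y>T$ at both tests. By (B1), $x>356$ and $y<-356$ at both.

We apply (B2) to $x$ and to $y$. The two tests lie in a common row, or in a set $N(\kappa)$ on which $x\le363$. They also lie in a common column, or in a set $N(\rho)$ on which $y\ge-363$. The second alternative cannot hold both times, since $726<T$. Each of the other three combinations contradicts Lemma~\ref{lem:lines}(1).
\end{proof}

The \emph{block vertices} of $B$ are its block points, its shifts and the inner vertices of its gadgets. The \emph{fiber vertices} are the fiber points and the inner vertices of fiber lanes. We now bound the distance of every pair of vertices by $1000$. When a pair contains a terminal, we may assume by mirror symmetry that it is some $s_a$.

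\paragraph*{Case 1: Neither vertex is a terminal.}
Every inner vertex is adjacent to its reduced center or to a fiber point. If one of the two vertices is a fiber vertex, the distance is thus at most $341+641.5+2<1000$. If they are block vertices of different blocks, it is at most $641.5+1+2$.

Suppose that both are block vertices of $B$. Replace each inner vertex by its reduced center, and call the resulting points $x',y'$. Let $T$ be $1000$ minus the number of replaced vertices. We need $d(x',y')\le T$. Let $x,y$ be the block points that agree with $x',y'$ on $B$. If $\|x-y\|\le T$, the edge between $x'$ and $y'$ suffices. Otherwise, by (B3) and Lemma~\ref{lem:unique}, exactly one coordinate differs by more than $T$. So $x$ and $y$, in some order, form a request, and Lemma~\ref{lem:serve} applies.

\paragraph*{Case 2: $s_a$ and a block point or shift $y'$ of $B$.}
At every test other than $a$, the two points differ by at most $300+641.5$. If $y'(a)\ge0$, the edge between them suffices. So assume that $y'(a)<0$.

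If $a\in B$, let $y$ be the block point that agrees with $y'$ on $B$. Then $(s_a,y,a,1000)$ is a request. A set $S^\pm_{\mu,\nu}$ misses the fiber through $a$ on which the $\nu$th $V$-component is constant. So $y'$ vanishes on the other tests of some fiber through $a$, and Lemma~\ref{lem:serve} applies.

If $a\notin B$, then $y'=\bar c_v-\one_{S^+_{\mu,\nu}}$ with $\mu=\chi^+(a)$. We use the bridge on the cell $C\ni a$ inside a row. Since $s_a=300$ on $C\setminus\{a\}$, we have $\|s_a-p_a\|\le358.5$. On $C$, the point $y'$ equals $-1$ at the tests of color $\mu$, where $o_a\le639$, and equals $0$ at the other tests. Outside $C$, we have $o_a=0$ and $|y'|\le640$ by (B1). Hence $\|o_a-y'\|\le640$, and the distance is at most $358.5+1.5+640=1000$.

\paragraph*{Case 3: $s_a$ and an inner vertex $v$ of a gadget of $B$.}
Let $y'=\bar c_v+\one_{S^-_{\mu,\nu}}$ with $\mu=\chi^-(a)$. This point is adjacent to $v$, so it suffices to choose $\nu$ such that $d(s_a,y')\le999$.

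If $a\notin B$, choose $\nu$ so that $a\in S^-_{\mu,\nu}$. Then $y'(a)=1$ and $\|s_a-y'\|=999$. If $a\in B$, take $\nu=1$, so that $y'=1$ on the other tests of one fiber through $a$. If $\bar c_v(a)\ge1$, then again $\|s_a-y'\|\le999$. Otherwise $(s_a,\bar c_v,a,999)$ is a request, and Lemma~\ref{lem:serve} applies.

\paragraph*{Case 4: $s_a$ and a fiber vertex.}
Let the fiber vertex belong to the lane of a request $(x,y,a_0,T)$ on a fiber $\ell$. Let $z$ be the vertex itself if it is a point, and its center otherwise. Identify every block with $\Gamma$. By (F2) and (B2), the negative coordinates of $z$ in the block of $a$ lie in the union of four sets:
\begin{itemize}
\item the set $\{a_0\}$;
\item a column or a set $N(\rho')$ coming from $x$, and another such set coming from $y$;
\item one more column, if $z$ was obtained from a center by subtracting an indicator vector.
\end{itemize}
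By Lemma~\ref{lem:lines}(2), each of these sets meets at most one row through $a$ in a test other than $a$. There are five rows through $a$. So for one of them, $\rho$, we have $z\ge0$ on $\rho\setminus\{a\}$, and $\rho\setminus\{a\}$ misses $\ell$.

Use the bare lane on $\rho$. We have $\|s_a-p_a\|\le360$, so $d(s_a,o_a)\le363$. If $z$ is a fiber point, then $|o_a-z|\le637$ on $\rho\setminus\{a\}$, and $|o_a-z|\le137+341$ elsewhere. The distance is at most $363+637=1000$.

If the fiber vertex is inner, consider the point to which it is attached by raising the row $\rho$. This point is at least $1$ on $\rho\setminus\{a\}$, so it is within $636$ of $o_a$. The distance is at most $363+636+1=1000$.

\paragraph*{Case 5: Two terminals.}
We have $\|s_a-s_b\|\le1000$ for all $a,b$. We also have $\|s_a-t_b\|\le1000$ unless $a$ and $b$ share a row or a column. By mirror symmetry, assume that they share a column $\kappa$, where possibly $a=b$. Let $\rho$ be a row through $a$, and use the covered lane on $\rho$. By Lemma~\ref{lem:lines}(3), $s_a$ vanishes on $N(\rho)$. Hence $\|s_a-p_a\|\le360$ and $d(s_a,o_a)\le363$.

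Suppose that $a\ne b$. Then $b\in N(\rho)$, so $o_a(b)-t_b(b)=-363+1000=637$. By Lemma~\ref{lem:lines}(1) and (2), $t_b$ vanishes on $\rho\setminus\{a\}$, where $|o_a|\le637$. At $a$ the difference is $437$, and at all other tests it is at most $400$. So $d(s_a,t_b)\le363+637=1000$.

Finally, suppose that $a=b$. Let $o'_a$ be the exit port of the covered lane on $\kappa$, so that $d(t_a,o'_a)\le363$. By Lemma~\ref{lem:lines}(3), the two exit ports are as follows.
\[
\begin{array}{c|cccccc}
 & a & \rho\setminus\{a\} & \kappa\setminus\{a\} & N(\rho)\setminus\kappa & N(\kappa)\setminus\rho & \text{rest of the block}\\ \hline
o_a & 137 & [137,637] & -363 & -363 & 100 & 100\\
o'_a & -137 & 363 & [-637,-137] & -100 & 363 & -100
\end{array}
\]
Thus $\|o_a-o'_a\|\le274$, and $d(s_a,t_a)\le363+274+363=1000$.

\medskip
This completes the proof of Theorem~\ref{thm:graph}.\qed

\section{Conditional Lower Bounds}\label{sec:lb}
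\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix an absolute constant $K$ such that $|\Omega|$ and all the $q^{O(1)}$ terms in Lemma~\ref{lem:label} and Theorem~\ref{thm:graph} are at most $q^K$. Let $D=1000Z$ and $c_0=1/(6K)$. For Diameter-2, put $\gamma=1$. Then in both problems $\sigma\ge n^\gamma$ and $\delta\le c_0\gamma$.

We may assume that $n$ is large. Choose a prime $q$ with $\sigma^{1/K}/2\le q\le\sigma^{1/K}$. Then $|\Omega|\le\sigma$, and Lemma~\ref{lem:label} gives an injective labeling $\lambda$. For every $w\in\Z_\sigma^k$, the map $\lambda+w$ is also an injective labeling. If $w$ is uniformly random, its image contains any fixed query with probability $|\Omega|/\sigma^k$. So $O(\sigma^k\log n/|\Omega|)$ random choices of $w$ cover all queries with high probability.

For each choice, build the graph of Theorem~\ref{thm:graph} and multiply its lengths by $Z$. The weights now lie in $\{1,\dots,2D\}$. The diameter is at most $D$ if all queries in the image of $\lambda+w$ are true, and at least $2D$ otherwise. Run the assumed algorithm on each graph, with $O(\log n)$ repetitions if it is randomized. Accept if every graph has diameter at most $D$.

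Since $q^K\le\sigma\le W$, each graph has at most $m=O(W|\Omega|/q)=O(n^3)$ edges. Hence $m^\delta=O(\sigma^{3c_0})$. Also $q=\Theta(\sigma^{6c_0})$. The total time, including the preprocessing of the input, is
\[
\tO\left(\frac{\sigma^k}{|\Omega|}\cdot\frac{W|\Omega|}{q}\cdot\sigma^{3c_0}\right)=\tO\big(W\sigma^{k-3c_0}\big).
\]
This is $\tO(n^{3-3c_0})$ for Diameter-2 and $\tO(n\sigma^{4-3c_0})$ for Sparse Triangle Collection.

The groups are used only to lay out a pattern that is independent of the input. For Diameter-2, each possible edge of a constructed graph is either always present or is a copy of one entry of the input adjacency matrix. So the reduction is combinatorial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For every $\eps>0$, a $(2-\eps)$-approximation distinguishes $D$ from $2D$. By Theorem~\ref{thm:main} we can take $c=c_0$ under Hypothesis~\ref{h1}, and $c=c_0\gamma$ under Hypothesis~\ref{h2}.

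The Bichromatic Diameter is the largest distance between the two sides of a given partition $S\cup T$ of the vertices. Let $S$ be the vertex set of our graph. Let $T$ contain one new copy of each vertex, joined to the original by an edge of weight $0$. The Bichromatic Diameter of the new graph equals the diameter of the old one, so the same bounds follow.
\end{proof}

\end{document}
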